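\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\EE}{\mathop{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Trace functions at primes in almost all very short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that sums of a trace function over primes exhibit
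cancellation in almost all intervals whose length is a power of $\log X$.
The result holds for every non-exceptional trace function, in the sense of
Fouvry, Kowalski and Michel, to a prime modulus between a power of $\log X$
and $X^{1/4-\eps}$. In particular, Kloosterman sums evaluated at the primes
of such an interval obey the Sato--Tate law, for almost every choice of a
prime as its left endpoint.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%

Sums over primes of oscillating functions modulo a large prime $q$ go back to
Vinogradov. Karatsuba \cite{Ka} obtained strong bounds for the shifted
characters $\chi(p+a)$, and Fouvry and Michel \cite{FM} treated exponentials of
rational functions. These examples, along with Kloosterman sums and many
others, are trace functions of $\ell$-adic sheaves. Fouvry, Kowalski and
Michel \cite{FKM1} proved that every trace function $K$, apart from products of
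an additive and a multiplicative character, satisfies
\be\label{FKM}
 \sum_{p\le X}K(p)\ll X(1+q/X)^{1/12}q^{-1/48+\eps}.
\ee
For $q\le X$, this gives cancellation in intervals of length $Xq^{-1/50}$.

Much shorter intervals should be accessible if a small proportion of them may be
discarded. Assuming the Riemann Hypothesis, Selberg \cite{Se} proved the prime
number theorem in almost all intervals of length $(\log X)^{2+\eps}$.
Unconditionally, the work of Guth and Maynard \cite{GM} gives the length
$X^{2/15+\eps}$, and Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen
\cite{MRSTT} handled twists by nilsequences in almost all intervals of length
$X^{1/3+\eps}$. For the M\"obius function one can take any length tending to
infinity \cite{MR,MRT}, but those arguments rely on small prime factors and do
not apply to the primes. For shifted characters or Kloosterman sums at primes,
we know of no earlier unconditional result in intervals of length $X^{o(1)}$.

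Here we show that the cancellation in \eqref{FKM} is already present in almost
all intervals of polylogarithmic length. By a \emph{trace function} modulo $q$
we mean the trace function $K:\FF_q\to\CC$ of a geometrically irreducible
middle-extension $\ell$-adic sheaf on the affine line over $\FF_q$, pointwise pure
of weight $0$ where it is lisse. Its \emph{conductor} is the sum of the rank, the
number of singular points and the Swan conductors; see \cite{FKM1,FKMS}. Write
$e(x)=e^{2\pi ix}$. We call $K$ \emph{exceptional} if
$K(x)=\alpha\chi(x)e(ax/q)$ for all $x\ne0$, with $\alpha\in\CC$, $a\in\FF_q$ and
$\chi$ a multiplicative character, possibly trivial.

\begin{thm}\label{main}
There is an absolute constant $\kappa$, and for each $\eps>0$ there is
$c=c(\eps)>0$, with the following property. Let $q\le X^{1/4-\eps}$ be prime, and
let $K$ be a non-exceptional trace function modulo $q$ of conductor at most $\cc$.
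Uniformly for integers $1\le H\le X$ and $\theta\in\RR$,
\[
 \sum_{0\le x\le X}\Big|\sum_{x<n\le x+H}\Lambda(n)K(n)e(\theta n)\Big|^2
 \ll_{\eps,\cc}\frac{XH^2(\log X)^{\kappa}}{\min(H,q)^{c}}.
\]
The same bound holds with $\mu$ in place of $\Lambda$.
\end{thm}

{\bf Remarks.} (i) The theorem saves any prescribed power of $\log X$ once $H$
and $q$ exceed a suitable power of $\log X$. For large $q$ it applies to
$\chi(n+a)$ with $\chi$ nonprincipal and $q\nmid a$, to $e(a\overline n/q)$ with
$q\nmid a$, and to every trace function of rank at least $2$.

(ii) One may try to expand $K$ in Dirichlet characters and use the Generalized
Riemann Hypothesis for each of them. This can lose a factor $q$ in the mean
square, and then gives nothing for $H<q$.

(iii) Some restriction on $K$ is needed, since the bound is false for
$K(n)=e(an/q)$ and $\theta=-a/q$. We obtain nothing for $K=\chi$. We also fall
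short of the range $q\le X^{4/3-\eps}$ in which \eqref{FKM} is nontrivial. The
proof gives $c=\min(\eps/56,2^{-19})$, a value we have not tried to improve.

\medskip

Because Theorem \ref{main} is uniform in $\theta$, it controls the correlation of
$\Lambda K$ with most small shifts of an arbitrary sequence.

\begin{thm}\label{shifts}
Under the hypotheses of Theorem \ref{main}, let $H\le X^{1/2}$. For any complex
numbers $b_n$,
\[
 \sum_{|h|\le H}\Big|\sum_{n\le X}\Lambda(n)K(n)b_{n+h}\Big|^2
 \ll_{\eps,\cc}\frac{XH(\log X)^{\kappa}}{\min(H,q)^{c}}\sum_{|n|\le 2X}|b_n|^2 .
\]
\end{thm}

Taking $b_n=\Lambda(n)$, we see that sums of $K(p)$ over prime pairs $p,p+h$
cancel for almost all $h$ up to a power of $\log X$.

We do not show that most of the intervals in Theorem \ref{main} contain primes.
However, most intervals which \emph{begin} at a prime contain many, and this is
enough for an equidistribution theorem.

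\begin{thm}\label{equi}
For each $\eps>0$ there is $\kappa_1=\kappa_1(\eps)$ with the following property.
Let $K$ be as in Theorem \ref{main}, and suppose that
\be\label{ranges}
 (\log X)^{\kappa_1}\le q\le X^{1/4-\eps},\qquad
 (\log X)^{\kappa_1}\le H\le X^{1/2}.
\ee
For all but $O_{\eps,\cc}(X/\log^3X)$ primes $p\le X$, the interval $(p,p+H]$
contains at least $H/\log^3X$ primes $p'$, and
\[
 \frac{1}{\pi(p+H)-\pi(p)}\sum_{p<p'\le p+H}K(p')\ll_{\eps,\cc}\frac1{\log X}.
\]
\end{thm}

As an illustration, define $\vartheta_n\in[0,\pi]$ for $q\nmid n$ by
\[
 \Kl(n;q)=q^{-1/2}\sum_{y\in\FF_q^\times}e\Big(\frac{ny+\overline y}{q}\Big)
 =2\cos\vartheta_n .
\]

\begin{cor}\label{ST}
Fix $\eps,\eta>0$ and an interval $I\subset[0,\pi]$, and assume \eqref{ranges}.
For all but $O(X/\log^3X)$ primes $p\le X$, the proportion of primes
$p'\in(p,p+H]$ with $\vartheta_{p'}\in I$ is within $\eta$ of
$\frac2\pi\int_I\sin^2u\,du$. Moreover, for large $X$ the sequence
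$(\Kl(p;q))_{p\le X}$ has $\gg X/(\log X)^{\kappa_1+1}$ sign changes.
\end{cor}

The main task is to bound the mean square of a bilinear sum. This leads to pairs
of products $mn$ and $m'n'$ with a small difference, and we read the difference as
the determinant of the vectors $(m,n')$ and $(m',n)$. This device is not new.
Determinant equations with general coefficients were studied by Duke, Friedlander
and Iwaniec \cite{DFI}, and they drive recent bilinear estimates for shifted
products; see Lichtman \cite{Li}, and Hu, L\"u, Wang and Wu \cite{HLWW}, where the
variables are paired into vectors in the same way. Two applications of Cauchy's
inequality remove the coefficients and leave a product of eight values of $K$,
summed over integer matrices. To estimate this for every $K$, we first split the
interval into progressions with a variable difference $t$, which becomes the
determinant of the matrix. The eight factors then combine into four functions of
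linear forms in two variables, one of which is $t$. This brings the inverse
theorem of \cite{FKM2} into play, and its bound is sharp enough that a very short
average over $t$ suffices.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Standard facts about trace functions}
%%%%%%%%%%%%%%%%%%%%%%%%%

Implied constants may depend on $\eps$ and $\cc$, and we assume that $q$ is large in
terms of these. The symbol $\EE$ denotes an average, over $\FF_q$ unless another
set is indicated. For $F:\FF_q\to\CC$ put $\Delta_hF(x)=F(x+h)\overline{F(x)}$. The
Gowers norms are given by $\|F\|_{U^1}=|\EE_xF(x)|$ and
\be\label{gowers}
 \|F\|_{U^r}^{2^r}=\EE_h\|\Delta_hF\|_{U^{r-1}}^{2^{r-1}}\qquad(r\ge2).
\ee
They satisfy the triangle inequality, are invariant under invertible affine
substitutions, and obey
\be\label{polycorr}
 \big|\EE_xF(x)e(-P(x)/q)\big|\le\|F\|_{U^r}\qquad(P\in\FF_q[x],\ \deg P<r);
\ee
see \cite[Ch.~11]{TV}. We need only $r\le4$.

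Let $\TT(D)$ be the set of functions $E+\sum_i\beta_iK_i$ on $\FF_q$, where the sum
has at most $D$ terms, $|\beta_i|\le D$, each $K_i$ is a trace function of conductor
at most $D$, and $E$ is bounded by $D$ and supported on at most $D$ points. We use
four known facts. In them $K,K_1,K_2$ are trace functions of conductor at most $D$,
and implied constants depend only on $D$.

\begin{enumerate}
\item[(a)] We have $K\ll1$. If $a\ne0$ and $\deg P\le3$, then $K(ax+b)$ and
$K(x)e(P(x)/q)$ are trace functions of conductor $O(1)$. Products, complex conjugates
and invertible affine substitutions of members of $\TT(D)$ belong to $\TT(O(1))$.

\item[(b)] We have $\EE|K|^2=1+O(q^{-1/2})$. Also $\EE K_1\overline{K_2}\ll q^{-1/2}$
unless the two sheaves are geometrically isomorphic, in which case
$K_1=\alpha K_2$ with $|\alpha|=1$.

\item[(c)] If $K$ is not exceptional, then
$\EE_xK(x)\overline{K(\lambda x)}\ll q^{-1/2}$ for all but $O(1)$ values of
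$\lambda\in\FF_q^\times$.

\item[(d)] For $2\le r\le4$, either $\|K\|_{U^r}^{2^r}\ll1/q$, or
$K(x)=\alpha e(P(x)/q)$ with $|\alpha|=1$ and $\deg P<r$.
\end{enumerate}

For (a) see \cite{FKM1,FKMS}. The assertion about products comes from splitting a
tensor product into arithmetically irreducible constituents, each of which either
is geometrically irreducible or has trace zero at the rational points where it is
lisse. Fact (b) is the usual consequence of Deligne's theorem \cite{De}; see
\cite{FKMS}. Fact (c) is a special case of the theorem on the paucity of large
correlations in \cite[\S6]{FKM1}, and (d) is the inverse theorem of \cite{FKM2}.

\begin{lem}\label{split}
Let $F\in\TT(D)$ and $2\le r\le4$. Then
\[
 F(x)=F^\circ(x)+\sum_P\beta_Pe(P(x)/q),
\]
where $P$ runs over at most $D$ polynomials of degree less than $r$,
$F^\circ\in\TT(D)$, and
\[
 \|F^\circ\|_{U^r}^{2^r}\ll_D\frac1q,\qquad
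 \beta_P=\EE_xF(x)e(-P(x)/q)+O_D\big(q^{-1/2^r}\big).
\]
\end{lem}

\begin{proof}
Collect the $K_i$ which satisfy the second alternative in (d), arranging that the
polynomials are distinct and have no constant term. Let $F^\circ$ be what remains.
Since $\|E\|_{U^r}^{2^r}\ll1/q$, the triangle inequality gives the bound for
$F^\circ$. The formula for $\beta_P$ follows from \eqref{polycorr}, applied to
$F^\circ$, and Weil's bound for the differences of the polynomials.
\end{proof}

We say that $K$ is \emph{of polynomial type} if $K(x)=\alpha\chi(x)e(P(x)/q)$ for
all $x\ne0$, with $\deg P\le3$.

\begin{lem}\label{dilates}
Let $K$ be a trace function of conductor at most $\cc$ which is not of polynomial
type. For all but $O(1)$ values of $\lambda\in\FF_q^\times$, the function
$F(x)=K(x)\overline{K(\lambda x)}$ satisfies $\|F\|_{U^4}\ll q^{-1/16}$.
\end{lem}

\begin{proof}
Let $G$ be the set of $\lambda$ for which there is an identity
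$K(\lambda x)=\alpha K(x)e(P(x)/q)$ with $|\alpha|=1$, $\deg P\le3$ and $P(0)=0$.
If $\lambda\notin G$, then (a) and (b) show that every $\beta_P$ in Lemma
\ref{split}, with $r=4$, is $O(q^{-1/16})$. The bound for $F$ follows, and it remains
to prove that $|G|\ll1$.

The set $G$ is a subgroup of $\FF_q^\times$. Suppose that $|G|>3$, and let $\lambda_0$
be a generator, with polynomial $P$. Since $\lambda_0^j\ne1$ for $1\le j\le3$, we can
write $P(x)=R(\lambda_0x)-R(x)$ with $\deg R\le3$. The trace function
$K_0(x)=K(x)e(-R(x)/q)$ then satisfies $K_0(\lambda_0x)=\alpha K_0(x)$. By (b),
\[
 \big|\EE_xK_0(x)\overline{K_0(\lambda x)}\big|=1+O(q^{-1/2})\qquad(\lambda\in G).
\]
As $K$ is not of polynomial type, $K_0$ is not exceptional, and (c) gives $|G|\ll1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sums over matrices of small determinant}
%%%%%%%%%%%%%%%%%%%%%%%%%

The first lemma is a version of the generalized von Neumann inequality of Gowers
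(cf.\ \cite[Ch.~11]{TV}) in which one variable has a very short range.

\begin{lem}\label{neumann}
Let $1\le r\le4$ and $1\le T\le q$. Suppose that $F_1\in\TT(D)$, that $|F_j|\le D$
for $2\le j\le r$, and that $\sigma_1,\dots,\sigma_r\in\FF_q$ are distinct. Then
\[
 \frac1T\sum_{1\le t\le T}\Big|\EE_x\prod_{j=1}^rF_j(x+\sigma_jt)\Big|
 \ll_D\Big(\|F_1\|_{U^r}+\frac1T\Big)^{c_r},
\]
where $c_1=1$ and $c_r=c_{r-1}/2^r$. In particular $c_4=2^{-9}$.
\end{lem}

\begin{proof}
The case $r=1$ is immediate, so let $r\ge2$ and argue by induction. By Lemma
\ref{split} and \eqref{polycorr}, replacing $F_1$ by $F_1^\circ$ changes the left side
by $O(\|F_1\|_{U^r}+q^{-1/2^r})$, which is acceptable. We may therefore assume that
$\|F_1\|_{U^r}^{2^r}\ll1/q$. Translating $x$ by $-\sigma_rt$, we may also assume that
$\sigma_r=0$, and so $\sigma_1\ne0$.

Call the left side $\Theta$. For suitable numbers $\omega_t$ of modulus $1$,
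\[
 \Theta=\EE_xF_r(x)\,\frac1T\sum_{t\le T}\omega_t\prod_{j<r}F_j(x+\sigma_jt).
\]
Apply Cauchy's inequality in $x$ and expand the square. By (a) and the induction
hypothesis,
\begin{align*}
 \Theta^2&\ll\frac1T\sum_{|h|<T}\frac1T\sum_{t\le T}
 \Big|\EE_x\prod_{j<r}(\Delta_{\sigma_jh}F_j)(x+\sigma_jt)\Big|\\
 &\ll\frac1T\sum_{|h|<T}
 \Big(\|\Delta_{\sigma_1h}F_1\|_{U^{r-1}}+\frac1T\Big)^{c_{r-1}}.
\end{align*}
The numbers $\sigma_1h$ cover each residue class at most twice, so \eqref{gowers} gives
\[
 \sum_{|h|<T}\|\Delta_{\sigma_1h}F_1\|_{U^{r-1}}^{2^{r-1}}
 \le2q\|F_1\|_{U^r}^{2^r}\ll1 .
\]
H\"older's inequality now yields $\Theta^2\ll T^{-c_{r-1}/2^{r-1}}=T^{-2c_r}$.
\end{proof}

Next, take four pairs $(x_j,y_j)$ indexed by $j\in\ZZ/4\ZZ$, with $y_0=0$, and put
$k_{ij}=x_iy_j-x_jy_i$. We consider the conditions
\be\label{generic}
 k_{ij}\ne0\quad(i\ne j),\qquad
 k_{01}^\nu k_{12}\ne k_{03}^\nu k_{32}\quad(\nu=1,2).
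\ee
For $A\in\FF_q^\times$ and $B,C,t\in\FF_q$, let
\be\label{mn}
 m_j=x_jA+y_jB,\qquad n_j=(m_jC+y_jt)/A .
\ee
Thus $(m_j,n_j)=x_j(A,C)+y_j(B,E)$ where $AE-BC=t$, and $m_in_j-m_jn_i=tk_{ij}$. Define
\be\label{Phi}
 \Phi_{A,t}(B,C)=\prod_{j}K(m_jn_{j+1})\overline{K(m_{j+1}n_j)} .
\ee

\begin{lem}\label{complete}
Let $K$ be a non-exceptional trace function of conductor at most $\cc$, and suppose
that \eqref{generic} holds in $\FF_q$. For $A\in\FF_q^\times$ and $1\le T\le q^{1/2}$,
\[
 \frac1T\sum_{1\le t\le T}\Big|\EE_{B,C}\Phi_{A,t}(B,C)\Big|\ll T^{-1/2^{12}} .
\]
\end{lem}

\begin{proof}
Since $k_{0j}=x_0y_j$, none of $x_0,y_1,y_2,y_3$ is zero. Hence every $m_j$ is nonzero,
apart from at most three values of $B$. Discarding $O(1)$ values of $B$ or of $C$
costs $O(1/q)$. We consider two cases.

Case 1: $K$ is not of polynomial type. Fix $B$ with all $m_j\ne0$, and put
$\sigma_j=y_j/m_j$. These are distinct, because
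$\sigma_j-\sigma_i=Ak_{ij}/(m_im_j)$. Grouping the two factors in \eqref{Phi} which
contain $n_j$, we get
\[
 \Phi_{A,t}(B,C)=\prod_jF_j(C+\sigma_jt),\qquad
 F_j(u)=K\Big(\frac{m_{j-1}m_ju}{A}\Big)\overline{K\Big(\frac{m_{j+1}m_ju}{A}\Big)} .
\]
The functions $F_j$ do not depend on $t$, and $F_1$ is a dilate of
$K(u)\overline{K(\lambda u)}$ with $\lambda=m_2/m_0$. Distinct $B$ give distinct
$\lambda$. By Lemma \ref{dilates}, $\|F_1\|_{U^4}\ll q^{-1/16}\le T^{-1/8}$ for all but
$O(1)$ values of $B$. Lemma \ref{neumann} completes this case.

Case 2: $K(x)=\alpha\chi(x)e(P(x)/q)$ for $x\ne0$, where $\deg P=\nu+1$ and
$\nu\in\{1,2\}$. When all $m_j$ and $n_j$ are nonzero, the values of $\chi$ in
\eqref{Phi} cancel, and $\Phi_{A,t}(B,C)=|\alpha|^8e(\Pi/q)$ with
\[
 \Pi=\sum_j\big(P(m_jn_{j+1})-P(m_jn_{j+1}-tk_{j,j+1})\big).
\]
As a polynomial in $C$, this has degree at most $\nu$. If $a$ is the leading coefficient
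of $P$, the coefficient of $C^\nu$ is
\[
 (\nu+1)atA^{-\nu}\sum_jk_{j,j+1}(m_jm_{j+1})^\nu .
\]
The last sum is a polynomial in $B$, in which $B^{2\nu}$ has coefficient
\[
 y_2^\nu(k_{12}y_1^\nu+k_{23}y_3^\nu)
 =(y_2/x_0)^\nu\big(k_{01}^\nu k_{12}-k_{03}^\nu k_{32}\big)\ne0 .
\]
So for all but $O(1)$ values of $B$, the polynomial $\Pi$ has degree exactly $\nu$ in $C$,
and the average over $C$ is $O(q^{-1/2})$.
\end{proof}

We pass from integer matrices to matrices over $\FF_q$ by the usual completion method.

\begin{lem}\label{hyperbola}
Let $A\ge1$ and $t$ be integers with $(A,qt)=1$, and let $N\ge A$. Let $I$ and $J$ be sets
of consecutive integers with $|I|\le A$ and $|J|\le N$. For any $\Phi:\FF_q^2\to\CC$ with
$|\Phi|\le1$,
\[
 \sum_{\substack{B\in I,\ C\in J\\ BC\equiv-t\ (\mathrm{mod}\ A)}}\Phi(B,C)
 =\frac{|I||J|\phi(A)}{A^2}\EE\Phi
 +O\Big(q\Big(N^{1/2}+\frac NA\Big)\tau(A)^2\log^2(Aq)\Big).
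\]
\end{lem}

\begin{proof}
Put $\widehat\Phi(r,s)=\sum_{B,C\in\FF_q}\Phi(B,C)e((rB+sC)/q)$, so that
$\sum_{r,s\in\FF_q}|\widehat\Phi(r,s)|^2\le q^4$. Put
$\widehat I(r)=\sum_{B\in I}e(-rB/(Aq))$, and define $\widehat J$ likewise. By Fourier
inversion and the Chinese Remainder Theorem, our sum equals
\[
 \frac1{(Aq)^2}\sum_{-Aq/2<r,s\le Aq/2}\widehat I(r)\widehat J(s)\,
 S(\overline qr,-\overline qts;A)\,\widehat\Phi(\overline Ar,\overline As),
\]
where $S$ is the Kloosterman sum and the inverses are taken modulo $A$ and $q$
respectively. We have $|\widehat I(r)|\le\min(A,Aq/|r|)$ and
$|\widehat J(s)|\le\min(N,Aq/|s|)$.

The term $r=s=0$ is the main term. If exactly one of $r,s$ vanishes, then $S$ is a
Ramanujan sum. These terms contribute
\[
 \ll\frac{N}{A^2}\sum_{1\le r\le Aq}\frac{Aq}{r}(r,A)\ll\frac{qN}{A}\tau(A)\log(Aq).
\]

For the other terms we use Weil's bound $|S|\le\tau(A)(gA)^{1/2}$, where $g=(r,s,A)$
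\cite[Ch.~11]{IK}. Fix $g\mid A$, and write $r=\pm gr'$ and $s=\pm gs'$ with $r',s'\ge1$.
Split the ranges of $r'$ and $s'$ into blocks $(jq,(j+1)q]$ with $0\le j\le A$. For $Y\ge A$,
\[
 \sum_{jq<r'\le(j+1)q}\min\Big(Y,\frac{Aq}{gr'}\Big)^2\ll\frac{YAq}{g(j+1)^2}.
\]
On a product of two blocks, with the signs fixed, the arguments of $\widehat\Phi$ are
distinct. Applying Cauchy's inequality on each such product, we find that these terms
contribute
\[
 \ll\frac{\tau(A)}{(Aq)^2}\sum_{g\mid A}(gA)^{1/2}\,q^2\,\frac{Aq}{g}(AN)^{1/2}\log^2(Aq)
 \ll qN^{1/2}\tau(A)^2\log^2(Aq).\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The contribution of the bilinear terms}
%%%%%%%%%%%%%%%%%%%%%%%%%

From now on, $X,q,K,H,\theta$ are as in Theorem \ref{main}. We write $Y\lessapprox Y'$
if $Y\ll Y'(\log X)^{O(1)}$ with an absolute exponent. Put
\[
 Z=\min(H,q),\qquad\delta=\min(\eps/7,2^{-16}),\qquad
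 L=\lfloor Z^\delta\rfloor,\qquad T=Z^{1/2},
\]
and let $\PP$ be the set of primes in $(T/2,T]$. Theorem \ref{main} is trivial for bounded
$Z$, so we assume that $Z$ is large. Note that $Z\le X^{1/4}$. For finitely supported
$F:\ZZ\to\CC$, define
\be\label{Rt}
 R_t(F)=\sum_{0<|k|<L}\Big(1-\frac{|k|}L\Big)\sum_nF(n)\overline{F(n-kt)} .
\ee

\begin{lem}\label{typeII}
Suppose that $X^{1/4}\le M\le N$ and $MN\le2X$. Let $a$ and $b$ be supported on $(M,2M]$
and $(N,2N]$ respectively, with $|a_n|,|b_n|\le\tau(n)$. If
$F(n)=(a*b)(n)K(n)e(\theta n)$, then
\[
 \EE_{t\in\PP}|R_t(F)|\lessapprox XL^{7/8}.
\]
\end{lem}

\begin{proof}
Fix $t\in\PP$ for the moment. Since $F(n)\ll\tau(n)^3$, the terms of \eqref{Rt} with
$t\mid n$ contribute $\lessapprox XL/T\le X$. Let $R_t'$ be the sum of the other terms. Put
\[
 \VV=\{v\in\ZZ^2:M<v_1\le2M,\ t\nmid v_1\},\qquad\BB=\{v\in\VV:N<v_2\le2N\}.
\]
Let $\xi(v)=a_{v_1}\overline{b_{v_2}}$ if $v\in\BB$ and $t\nmid v_2$, and $\xi(v)=0$ otherwise.
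Writing $n=v_1w_2$ and $n-kt=w_1v_2$, we have $\det(v,w)=kt$ and
\[
 R_t'=\sum_{v,w\in\VV}\xi(v)\overline{\xi(w)}\KK(v,w),\qquad
 \KK(v,w)=W\Big(\frac{\det(v,w)}t\Big)K(v_1w_2)\overline{K(w_1v_2)} .
\]
Here $W(k)=(1-|k|/L)e(\theta kt)$ for integers $k$ with $0<|k|<L$, and $W=0$ elsewhere.
Observe that $\KK(w,v)=\overline{\KK(v,w)}$.

\medskip
\emph{Step 1: removing the coefficients.} Call two integer vectors \emph{adjacent} if their
determinant is $kt$ for an integer $k$ with $0<|k|<L$. Say that $z\in\ZZ^2$ is \emph{near}
$v\in\VV$ if $M<z_1\le2M$ and $\det(v,z)=kt$ for an integer $k$ with $|k|\le4L$.

Let $d(v)=\gcd(v_1,v_2)$. For $v\in\VV$ we have $t\nmid d(v)$, so $\det(v,z)=kt$ implies
$d(v)\mid k$. In particular $d(v)<L$ if $v$ is adjacent to any vector. For a given $k$, the
solutions $z$ differ by multiples of $v/d(v)$, so at most $d(v)$ of them have $M<z_1\le2M$.
Therefore
\be\label{degree}
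 \text{at most $9L$ vectors are near $v$, if $v\in\VV$ and $d(v)<L$.}
\ee
If $v,v'\in\VV$ are both adjacent to some $w\in\VV$, then each is near the other, because
\[
 w_1\det(v,v')=v_1'\det(v,w)+v_1\det(w,v').
\]

Let $G(v,v')=\sum_{w\in\VV}\KK(v,w)\KK(w,v')$. Cauchy's inequality in $w$ gives
\[
 |R_t'|^2\le\|\xi\|_2^2\sum_{v,v'\in\VV}\xi(v)\overline{\xi(v')}G(v,v').
\]
By \eqref{degree}, each row and column of $G$ has at most $9L$ nonzero entries. Hence the sum
of $|\xi(v)\xi(v')|^2$ over these entries is at most $9L\|\xi\|_4^4$. Both $\|\xi\|_2^2$ and
$\|\xi\|_4^4$ are $\lessapprox X$, so a second application of Cauchy's inequality gives
\be\label{RQ}
 |R_t'|^4\lessapprox X^3L\,Q_t,\qquad Q_t=\sum_{v\in\BB}\sum_{v'\in\VV}|G(v,v')|^2 .
\ee
Expanding the square, we see that $Q_t$ is the sum of the bounded quantities
\be\label{weight}
 \KK(v,w)\KK(w,v')\KK(v',w')\KK(w',v)
\ee
over all \emph{cycles}, that is, over all $(v,w,v',w')\in\BB\times\VV^3$ in which cyclically
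consecutive vectors are adjacent.

\medskip
\emph{Step 2: degenerate cycles.} Call a quadruple \emph{degenerate} if $\det(v,v')=0$, or
$\det(w,w')=0$, or
\be\label{third}
 \det(v,w)^\nu\det(w,v')=\det(v,w')^\nu\det(w',v')\quad\text{for $\nu=1$ or $\nu=2$}.
\ee
Since $4LT<X^{1/2}\le MN$, every vector near a point of $\BB$ lies in $[1,2M]\times[1,5N]$.
The sum of $d(z)$ over this box is $O(X\log X)$.

Given $v$, a cycle with $\det(v,v')=0$ allows at most $d(v)$ choices for $v'$ and $O(L^2)$
choices for $w,w'$. So there are $O(XL^2\log X)$ such cycles. Starting from $w$ instead, we get
the same bound for $\det(w,w')=0$. Finally, suppose that $\det(v,v')\ne0$ and \eqref{third} holds.
There are $O(XL^2)$ choices for $v,w,v'$. The vector $w'$ is determined by the integers
$k=\det(v,w')/t$ and $k'=\det(w',v')/t$, and $k^\nu k'$ is a given nonzero integer of modulus less
than $L^3$. By the divisor bound, there are $O(L^{1/2})$ choices for $w'$. In all, degenerate cycles
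contribute $\lessapprox XL^{5/2}$ to $Q_t$.

We now drop the condition $t\nmid w_1v_1'w_1'$. A \emph{configuration} is a nondegenerate quadruple
$(v,w,v',w')$ in which $v\in\BB$, the other three vectors are near $v$, and cyclically consecutive
vectors are adjacent. Every nondegenerate cycle is a configuration. Any other configuration contains
a vector $z$ near $v$ with $t\mid z_1$. Then $v_2z_1$ and $v_1z_2$ are positive multiples of $t$ which
differ by at most $4Lt$. The number of such pairs $(v,z)$ is
\[
 \ll L\sum_{n\le10X,\ t\mid n}\tau(n)^2\lessapprox XL/T,
\]
and each pair lies in $O(L^2)$ configurations. Hence
\be\label{QQ}
 Q_t\lessapprox XL^{5/2}+|Q_t^*|,
\ee
where $Q_t^*$ is the sum of \eqref{weight} over all configurations.

\medskip
\emph{Step 3: parametrizing the configurations.} Write $v=d\cdot(A,C)$ with $d=d(v)<L$. There is a
unique integer vector $(B,E)$ with $AE-BC=t$ and $0\le B<A$. The vectors $(A,C)$ and $(B,E)$ form a
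basis of the lattice $\{z:t\mid\det(v,z)\}$, since this lattice has index $t$. Thus $v,w,v',w'$ can be
written, in this order, as
\[
 x_j(A,C)+y_j(B,E)\qquad(j=0,1,2,3),
\]
with integers $x_j,y_j$ and $(x_0,y_0)=(d,0)$. Their mutual determinants are $tk_{ij}$, in the notation
of the last section. As they are near $v$, we have $|y_j|\le4L$ and $|x_j|\le2M/A+|y_j|\le6L$.

We call $(x_j,y_j)_{j}$ the \emph{shape} of the configuration. Besides the bounds just given, a shape
satisfies $|k_{j,j+1}|<L$, $|k_{02}|\le4L$ and \eqref{generic}. None of these conditions involves $t$,
and they allow $O(L^7)$ shapes. Since $L^3$ is small compared with $q$, \eqref{generic} also holds in $\FF_q$.

Conversely, the configurations of a given shape correspond exactly to the integers $A,B,C$ with
\begin{gather*}
 M<dA\le2M,\qquad t\nmid A,\qquad BC\equiv-t\pmod A,\qquad N<dC\le2N,\\
 0\le B<A,\qquad M<x_jA+y_jB\le2M\quad(j=1,2,3).
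\end{gather*}
Indeed, the congruence forces $A$ and $C$ to be coprime. For fixed $A$, the inequalities confine $B$ to an
interval with at most $A$ integers, and $C$ to an interval with at most $2N$ integers.

\medskip
\emph{Step 4: summation.} Fix a shape. Since $A$ and $C$ determine $B$, the terms with $q\mid A$ contribute
$O(X/q)$. If $q\nmid A$, then \eqref{weight} equals $\Phi_{A,t}(B,C)\prod_jW(k_{j,j+1})$. The last product has
modulus at most $1$ and does not depend on $A,B,C$. We apply Lemma \ref{hyperbola} for each $A$, with $2N$ in
place of $N$. Since $MN^{1/2}\le(MN)^{3/4}$ and $N\le2X^{3/4}$, the error terms total
\[
 \lessapprox q(MN^{1/2}+N)\ll qX^{3/4}\le X^{1-\eps}.
\]
The contribution of this shape to $Q_t^*$ is therefore
\[
 \lessapprox\frac Xq+X^{1-\eps}+N\sum_{A\le2M,\ q\nmid A}\Big|\EE_{B,C}\Phi_{A,t}(B,C)\Big| .
\]
Now average over $t\in\PP$. As $|\PP|\gg T/\log T$, we may extend the sum to all $t\le T$ and use Lemma
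\ref{complete}. Summing over the shapes and recalling the choice of $\delta$, we obtain
\[
 \EE_{t\in\PP}|Q_t^*|\lessapprox XL^7\big(Z^{-1/2^{13}}+X^{-\eps}\big)\ll X .
\]
By \eqref{RQ} and \eqref{QQ}, $\EE_{t\in\PP}|R_t'|^4\lessapprox X^4L^{7/2}$. The lemma follows from H\"older's
inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorems \ref{main} and \ref{shifts}}
%%%%%%%%%%%%%%%%%%%%%%%%%

Let $U=X^{1/3}$. The linear terms are simpler than the bilinear ones.

\begin{lem}\label{typeI}
Let $I\subset[1,2X]$ be an interval and $|a_d|\le\tau(d)$. Put
\[
 F(n)=\mathbf 1_I(n)K(n)e(\theta n)\sum_{d\mid n,\ d\le U}a_d .
\]
Then $\EE_{t\in\PP}|R_t(F)|\lessapprox X$.
\end{lem}

\begin{proof}
Let $\rho(h)=\EE_xK(x)\overline{K(x-h)}$. By \eqref{gowers} and fact (d),
\be\label{rho}
 \sum_{h\in\FF_q}|\rho(h)|^2=q\|K\|_{U^2}^4\ll1 .
\ee
Given $d,d'\le U$, the integers $n\in I\cap(I+h)$ with $d\mid n$ and $d'\mid n-h$ form a progression, possibly
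empty, of difference $g=\operatorname{lcm}(d,d')$. The sum of $K(n)\overline{K(n-h)}$ over it is
$O(X|\rho(h)|/g+q)$ if $q\nmid g$, and $O(X/g+1)$ otherwise. The pairs with a given $g$ have total weight at most
$\tau(g)^4$. Since $g\le U^2$ and $qU^2\le X^{11/12}$,
\[
 \sum_nF(n)\overline{F(n-h)}\lessapprox X|\rho(h)|+X/q+X^{11/12}.
\]
For fixed $k$ with $0<|k|<L$, the residues $kt$ with $t\in\PP$ are distinct modulo $q$. So \eqref{rho} gives
$\EE_{t\in\PP}|\rho(kt)|\lessapprox T^{-1/2}$. It remains to sum over $k$, using $L\le T^{1/2}\le X^{1/12}$.
\end{proof}

For finitely supported $F$, put
\[
 S(x)=\sum_{x<n\le x+H}F(n),\qquad V(F)=\sum_{x\in\ZZ}|S(x)|^2 .
\]
Then $V^{1/2}$ satisfies the triangle inequality, and $V(F)\le H^2\|F\|_2^2$. Let $t\in\PP$ and $0\le j<L$. The
difference $S(\cdot+jt)-S$ is a signed sum of at most $2LT$ translates of $F$. Averaging over $j$, we get
\[
 \|S\|_2\le\frac HL\Big\|\sum_{0\le j<L}F(\cdot+jt)\Big\|_2+2LT\|F\|_2 .
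\]
The square of the first norm on the right is $L(\|F\|_2^2+R_t(F))$. Since $L^3T^2\le H^2$, it follows that
\be\label{vdC}
 V(F)\ll\frac{H^2}{L}\Big(\|F\|_2^2+\EE_{t\in\PP}|R_t(F)|\Big).
\ee
Consequently, every function $F$ in Lemma \ref{typeII} or Lemma \ref{typeI} satisfies
\be\label{goal}
 V(F)\lessapprox XH^2L^{-1/8}.
\ee
The trivial bound gives \eqref{goal} as well if $F(n)\lessapprox\tau(n)^3$ and $F$ is supported on
$1\le n\ll X^{11/12}$. We call such a function \emph{short}.

We now use Vaughan's identities \cite[Ch.~13]{IK},
\begin{align*}
 \Lambda&=\Lambda_{\le U}+\mu_{\le U}*\log-(\mu_{\le U}*\Lambda_{\le U})*1+\mu_{>U}*(\Lambda_{>U}*1),\\
 \mu&=2\mu_{\le U}-(\mu_{\le U}*\mu_{\le U})*1+\mu_{>U}*(\mu_{>U}*1),
\end{align*}
where a subscript restricts the support. Multiply them by $K(n)e(\theta n)$. Only the values at $n\le2X$ occur in
Theorem \ref{main}, so we may replace each term by any function which agrees with it in this range.

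The first term in each identity is short. For $n\le2X$,
\[
 (\mu_{\le U}*\log)(n)=\int_1^{2X}\mathbf 1_{(y,2X]}(n)\sum_{d\mid n,\ d\le U}\mu(d)\,\frac{dy}y
 -\sum_{d\mid n,\ d\le U}\mu(d)\log d,
\]
so this term is covered by Lemma \ref{typeI} and Minkowski's inequality.

Next consider the terms $a*1$, where $a_d\lessapprox\tau(d)$ is supported on $d\le U^2$. Lemma \ref{typeI} covers the
part with $d\le U$. We split the rest into $O(\log^2X)$ pieces, in which $d\in(D,2D]$ and $n/d\in(M,2M]$, with
$U\le D\le U^2$ and $DM\le2X$. A piece is short if $M<X^{1/4}$. Otherwise Lemma \ref{typeII} applies to it, after
interchanging the two variables if necessary. In the last term of each identity both variables exceed $U$, so Lemma
\ref{typeII} applies to all of its dyadic pieces.

Thus the sum in Theorem \ref{main} is $\lessapprox XH^2L^{-1/8}$. This proves the theorem with $c=\delta/8$.

\begin{proof}[Proof of Theorem \ref{shifts}]
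We may assume that $b_n=0$ for $|n|>2X$, and that $\kappa\ge2$. Let $F=\Lambda K\mathbf 1_{[1,X]}$, and put
\begin{gather*}
 f(\alpha)=\sum_nF(n)e(n\alpha),\qquad g(\alpha)=\sum_nb_ne(-n\alpha),\\
 \Psi(\alpha)=\sum_{|h|<2H}\Big(1-\frac{|h|}{2H}\Big)e(h\alpha)\ge0 .
\end{gather*}
The inner sum in the theorem is $\int_0^1f(\alpha)g(\alpha)e(h\alpha)\,d\alpha$. We use a standard Fourier argument
(cf.\ \cite{MRT}). The sum over $h$ is at most
\begin{multline*}
 2\int_0^1\!\!\int_0^1f(\alpha)g(\alpha)\overline{f(\beta)g(\beta)}\,\Psi(\alpha-\beta)\,d\alpha\,d\beta\\
 \le2\int_0^1|g(\beta)|^2\int_0^1|f(\alpha)|^2\Psi(\alpha-\beta)\,d\alpha\,d\beta .
\end{multline*}
By Parseval's identity, the integral over $\alpha$ equals
\[
 \frac1{2H}\sum_{x\in\ZZ}\Big|\sum_{x<n\le x+2H}F(n)e(\beta n)\Big|^2 .
\]
Theorem \ref{main} bounds the part with $0\le x\le X-2H$ by $O(XH(\log X)^\kappa Z^{-c})$. The other values of $x$
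contribute $O(H^2\log^2X)$, which is acceptable since $H\le X^{1/2}$. Integrating over $\beta$ completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equidistribution. Proof of Theorem \ref{equi}}
%%%%%%%%%%%%%%%%%%%%%%%%%

Take $\kappa_1=(\kappa+9)/c$. Call a prime $p\le X$ \emph{poor} if $(p,p+H]$ contains fewer than $H/\log^3X$ primes.
Cover $[1,X]$ by $O(X/H)$ intervals of length $H$. By considering the first poor prime in such an interval, we see that the
interval has at most $1+H/\log^3X$ poor primes. Hence there are $O(X/\log^3X)$ poor primes in all.

Apply Theorem \ref{main} with $\theta=0$. The higher prime powers contribute $O(H^2X^{1/2}\log^2X)$ to the mean square, so
\[
 \sum_{0\le x\le X}\Big|\sum_{x<p'\le x+H}K(p')\log p'\Big|^2\ll\frac{XH^2}{\log^9X}.
\]
Thus the inner sum has modulus at most $H/\log^3X$ for all but $O(X/\log^3X)$ integers $x\le X$. If also $x\ge X^{3/4}$, then
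$\log p'=\log x+O(X^{-1/4})$ throughout the sum, and therefore
\[
 \sum_{x<p'\le x+H}K(p')\ll\frac H{\log^4X}.
\]
Taking $x$ to be a prime which is not poor, we obtain Theorem \ref{equi}.

\begin{proof}[Proof of Corollary \ref{ST}]
By Katz's theorem \cite{Kz}, the Kloosterman sheaf has geometric monodromy group $SL_2$. So for each fixed $j\ge1$, the function
\[
 K_j(n)=\frac{\sin((j+1)\vartheta_n)}{\sin\vartheta_n}\qquad(n\in\FF_q^\times)
\]
extends to a trace function of rank $j+1$ and conductor $O_j(1)$. By (b), it is not exceptional for large $q$. The functions
$\sin((j+1)u)/\sin u$ with $j\ge0$ span a dense subspace of $C[0,\pi]$, and those with $j\ge1$ have mean zero for the Sato--Tate
measure. Choose a majorant and a minorant of $\mathbf 1_I$ in this span whose means differ by at most $\eta/2$. Applying Theorem
\ref{equi} to the finitely many $K_j$ involved proves the first assertion.

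For the second, take $H=\lceil(\log X)^{\kappa_1}\rceil$, and use the first assertion with $I=[0,\pi/3]$ and $I=[2\pi/3,\pi]$.
For $\gg X/\log X$ primes $p\le X-H$, there is a sign change among the primes of $(p,p+H]$. Each sign change is counted at most
$H$ times.
\end{proof}

\end{document}
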